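\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\OS}{\mathcal H}
\newcommand{\e}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}\newtheorem{remark}{Remark}

\begin{document}
\title{A fragmented force for the two-dimensional Navier--Stokes equations:\\
growth of the attractor dimension at vanishing viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The classical lower bounds for the dimension of the global attractor of the
two-dimensional Navier--Stokes equations use forces, or domains, that change with
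the viscosity. We ask what happens when the torus and the force are fixed and the
viscosity alone tends to zero. By reflecting and periodising one unstable jet at
every dyadic scale, we build a single continuous force whose attractor has dimension
at least $G^{2/3}(\log G)^{-1-\e}$, up to a constant, for all large Grashof numbers
$G$. The exponent $2/3$ is optimal. We also build smooth forces for which the
dimension tends to infinity faster than any prescribed subpolynomial function of $G$.
Finally, we remove the logarithm from the Constantin--Foias--Temam upper bound: for
every force, the dimension is at most $C(1+G^{2/3})$.
\end{abstract}

\noindent\textbf{Keywords:} Navier--Stokes equations, attractor dimension,
hydrodynamic instability, periodisation.

\medskip
\noindent\textbf{AMS classification:} 35Q30, 35B41, 37L30, 76E05.

\section{Introduction}
\subsection{Scope of this article: one force, all small viscosities}

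This article is about the number of degrees of freedom of a stirred planar fluid.
Suppose that the container and the stirring force are chosen once and for all, and
that we lower the viscosity.
\begin{center}
\emph{Does the dimension of the attractor tend to infinity, and how fast can it do so?}
\end{center}
The question goes back to Kolmogorov's seminar of the late 1950s, see
\cite{Arnold,AK}. Kolmogorov's conjecture is about minimal attractors. We deal here
with the global attractor, which contains all of them, so that the growth of its
dimension is a necessary first step. This step cannot hold for every force: if the
force acts on the lowest Fourier modes only, the attractor is a point for every
viscosity \cite{Marchioro}.

In terms of the Grashof number $G$, the dimension is known to be at most of order
$G^{2/3}(\log G)^{1/3}$ \cite{CFT}, and there are examples in which it is at least
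of order $G^{2/3}$ \cite{Liu}. These examples leave the question open, because their
force is redesigned for each viscosity and its length scale tends to zero. To our
knowledge, no fixed force on a fixed torus was known for which the dimension is even
unbounded. Our main result, Theorem \ref{Th:Lower}, provides such forces and
identifies the largest possible growth exponent:
\begin{center}
\emph{A single force, fragmented at all dyadic scales, achieves the exponent $2/3$\\
along the whole vanishing viscosity limit.}
\end{center}

The idea comes from a problem in spatial ecology. To study optimal resource
distributions at small diffusivity, Mazari and Ruiz-Balet \cite{MRB} reflect and
periodise a single pattern. Its dyadic compressions reproduce, on intervals $I_k$
of diffusivities, what the pattern does on one reference interval, and the $I_k$
cover all small diffusivities. In their problem the pattern may be changed with $k$.
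In ours it may not, so all the compressions must be present in the same flow without
destroying each other. We achieve this by letting each scale travel at its own speed.

Section \ref{Se:Setting} describes the setting and earlier work, and Section
\ref{Se:Main} contains the statements. The lower bounds are proved in Section
\ref{Se:Lower} and the upper bound in Section \ref{Se:Upper}. Section \ref{Se:Ccl}
lists what remains open.

\subsection{Setting and bibliographical references}\label{Se:Setting}

We work on $\T^2=(\R/2\pi\Z)^2$, with coordinates $(x,y)$. Let $\mathbf H$ be the
space of divergence-free vector fields of $L^2(\T^2)$ with zero mean. For a viscosity
$\nu>0$ and a time-independent force $f\in\mathbf H$, we consider
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla\pi=f,\qquad u(t)\in\mathbf H .
\end{equation}
This equation has a global attractor $\A(f,\nu)\subset\mathbf H$, which is bounded in
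$H^1$ \cite{BVbook,Temam}. We write $\dim_H\leq\dim_F$ for its Hausdorff and fractal
dimensions. Throughout, $\|\cdot\|$ is the $L^2$ norm or the associated operator
norm, and
$$G:=\frac{\|f\|}{\nu^2}.$$

\paragraph{Upper bounds}
Constantin, Foias and Temam \cite{CFT} proved that, for large $G$,
\begin{equation}\label{Eq:CFT}
\dim_F\A(f,\nu)\leq C\,G^{2/3}(1+\log G)^{1/3}.
\end{equation}
A shorter proof is in \cite{DG}. The logarithm comes from a collective $L^\infty$
estimate of Constantin \cite{Constantin}. We know of no general bound without it.

\paragraph{Lower bounds}
The results closest to ours all count unstable directions of a steady state.
\begin{enumerate}
\item Building on the analysis of Kolmogorov flows by Meshalkin and Sinai \cite{MS},
Babin and Vishik \cite{BV83} obtained a lower bound that grows with the aspect ratio
of the torus.
\item On the square torus, Liu \cite{Liu} used forces proportional to $(\sin Ny,0)$.
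He found of order $N^2$ unstable modes, with $N$ of order $G^{1/3}$.
\item Kostianko, Ilyin, Stone and Zelik \cite{KISZ} replaced Kolmogorov flows by many
well-separated copies of one unstable vortex, which allowed them to treat bounded
domains. The size and number of the vortices depend on $G$.
\end{enumerate}
We borrow from \cite{KISZ} the principle that separated copies of an unstable flow
contribute independently. Placing rescaled copies of a flow in disjoint regions, in
order to treat all small diffusivities at once, was also done for the kinematic
dynamo in \cite{CSV}.

\paragraph{Results that we use}
We rely on three classical facts.
\begin{enumerate}
\item[(F1)] If the linearisation of \eqref{NS} at a steady state has at least $n$
eigenvalues with positive real part, counted with algebraic multiplicity, then
$\A(f,\nu)$ contains a local unstable manifold of dimension at least $n$. Hence
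$\dim_H\A(f,\nu)\geq n$. See \cite{BVbook} or \cite[Chapter VII]{Temam}.
\item[(F2)] Let $\mathcal L(t)$ be the linearised vorticity operator along a
trajectory of $\A(f,\nu)$. Let $\mathrm{Tr}_n(t)$ be the supremum of
$\sum_{j\leq n}\langle\mathcal L(t)\varphi_j,\varphi_j\rangle$ over real, mean-zero,
$L^2$-orthonormal families in $H^2(\T^2)$. Suppose that, for some $A_1,A_2>0$ and
all $n\geq1$,
$$\limsup_{t\to\infty}\ \sup_{u(0)\in\A(f,\nu)}\ \frac1t\int_0^t\mathrm{Tr}_n
\leq-A_1n^2+A_2 .$$
Then $\dim_F\A(f,\nu)\leq C(1+\sqrt{A_2/A_1})$, with $C$ absolute. See \cite{CFT} and
\cite[Chapters V and VI]{Temam}.
\item[(F3)] For such families, the Lieb--Thirring inequality
$\|\sum_j\varphi_j^2\|^2\leq C\sum_j\|\nabla\varphi_j\|^2$ holds with $C$ absolute
\cite[Appendix]{Temam}.
\end{enumerate}

\subsection{Main results}\label{Se:Main}

\begin{theorem}\label{Th:Lower}
The forces in the following statements are non-zero and do not depend on $\nu$.
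\begin{enumerate}
\item For every integer $s\geq0$ and every $\e>0$, there exist
$f\in\mathbf H\cap C^s(\T^2)$ and $\kappa,\nu_*>0$ such that
\begin{equation}\label{Eq:Main}
\forall\,0<\nu\leq\nu_*,\qquad
\dim_H\A(f,\nu)\geq\kappa\,\frac{G^{2/(3+s)}}{(\log G)^{1+\e}} .
\end{equation}
\item Let $h:(1,\infty)\to[1,\infty)$ satisfy $\log h(G)/\log G\to0$ as $G\to\infty$.
There exist $f\in\mathbf H\cap C^\infty(\T^2)$ and $\nu_*>0$ such that
$$\forall\,0<\nu\leq\nu_*,\qquad\dim_H\A(f,\nu)\geq h(G).$$
In particular, there is a smooth force such that $\dim_H\A(f,\nu)\to\infty$ as
$\nu\to0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Th:Upper}
There is an absolute constant $C$ such that, for all $f\in\mathbf H$ and $\nu>0$,
$$\dim_F\A(f,\nu)\leq C\,(1+G^{2/3}).$$
\end{theorem}

\begin{remark}
For the continuous force given by $s=0$, we obtain
$$\lim_{\nu\to0}\frac{\log\dim_H\A(f,\nu)}{\log G}
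=\lim_{\nu\to0}\frac{\log\dim_F\A(f,\nu)}{\log G}=\frac23 ,$$
and no force does better. Theorem \ref{Th:Upper} also matches the examples of
\cite{Liu} up to a constant factor, so it is optimal among bounds that depend only
on $G$. The proofs of the two theorems are independent.
\end{remark}

\begin{remark}
Our forces are shear forces, and they are smooth outside the line $\{y=0\}$. The
directions counted in Theorem \ref{Th:Lower} are unstable directions of the
corresponding steady shear flow. We make no claim about minimal attractors.
\end{remark}

\section{Proof of Theorem \ref{Th:Lower}}\label{Se:Lower}
\subsection{The influence of periodisation}\label{Se:Period}

Let $V\in C^2(\R/2\pi\Z)$ have mean $\overline V$, and set
\begin{equation}\label{Eq:Force}
f:=(-V''(y),0)\in\mathbf H .
\end{equation}
For every $\nu$, the field $\nu^{-1}(V-\overline V,0)$ is a steady state of
\eqref{NS}. The linearisation at this state, written for the vorticity, is
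$$\mathcal L\omega=-\frac{V-\overline V}{\nu}\,\partial_x\omega
-\frac{V''}{\nu}\,\partial_x(-\Delta)^{-1}\omega+\nu\Delta\omega .$$
For each integer $p\geq1$, it leaves invariant the functions $e^{ipx}\omega(y)$.

Given a real function $U$ of a variable $z$, on a circle or on $\R$, and parameters
$\alpha\geq1$ and $\sigma>0$, we introduce the Orr--Sommerfeld operator
$$\OS_U:=U+U''D^{-1}-i\sigma D,\qquad D:=\alpha^2-\partial_z^2 .$$
It acts on $L^2$ with domain $H^2$. Suppose that $V(y)=v+aU(Ny)$, with $v\in\R$ and
$a,N>0$. In the variable $z=Ny$, the restriction of $\mathcal L$ to the $p$-th mode is
\begin{equation}\label{Eq:Scaling}
-\frac{ip}{\nu}\left(v-\overline V+a\,\OS_U\right),\qquad\text{with}\quad
\alpha=\frac pN,\quad\sigma=\frac{\nu^2N}{\alpha a}.
\end{equation}
Each eigenvalue of $\OS_U$ with positive imaginary part therefore gives an eigenvalue
of $\mathcal L$ with positive real part and the same multiplicity. The speed $v$ plays
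no role in the growth rate.

We will find a compactly supported profile $W$ that is unstable for all
$\alpha\in[1,1+\eta]$ and $\sigma\in(0,\eta]$. Compress it by $N=2^k$, give it an
amplitude $a=4^{-k}b_k$, and repeat it periodically across a strip of width $w_k$.
The resulting force has size $b_k$. By \eqref{Eq:Scaling}, we expect this row of jets
to be unstable as soon as $\nu\leq\nu_k$, where
\begin{equation}\label{Eq:nuk}
\nu_k^2:=\eta\,8^{-k}b_k .
\end{equation}
There are of order $w_k2^k$ jets and of order $2^k$ admissible values of $p$, which
should give $w_k4^k$ unstable modes. As in \cite{MRB}, the intervals
$I_k:=(\nu_{k+1},\nu_k]$ will cover all small viscosities.

It remains to show that these modes survive in the presence of all the other rows.
This is not automatic, since $\mathcal L$ is not self-adjoint and the coarser rows are
much stronger. We place the rows on the steps of a smooth staircase. Seen from the
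$k$-th step, all the other rows move very fast, and this makes them a small
perturbation.

\subsection{Technical preliminaries}

\paragraph{Technical background}
For a bounded real function $U$ and $\Im c>0$, set
$$T:=U-c-i\sigma D .$$
We have $-\Im\langle Tu,u\rangle=(\Im c+\sigma\alpha^2)\|u\|^2+\sigma\|u'\|^2$, and so
\begin{equation}\label{Eq:T}
\|u\|\leq\frac{\|Tu\|}{\Im c},\qquad\sigma\|u'\|^2\leq\frac{\|Tu\|^2}{\Im c}.
\end{equation}
The adjoint of $T$ is its complex conjugate and satisfies the same bounds. Hence
$T:H^2\to L^2$ is invertible. We also need an operator form of Hurwitz's theorem.

\begin{lemma}\label{Le:Hurwitz}
Let $K_0$ be holomorphic near a closed disc, with values in the compact operators of
a Hilbert space. Assume that $I+K_0$ is invertible on the boundary circle, but not at
the centre. There exist $C,\gamma>0$ such that, for any other such holomorphic
function $K$ with $\|K-K_0\|\leq\gamma$ on the disc,
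\begin{enumerate}
\item $\|(I+K)^{-1}\|\leq C$ on the circle;
\item $I+K(c)$ has a non-trivial kernel for some $c$ inside the circle.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point follows from a Neumann series. If the second failed, then
$(I+K)^{-1}$ would be holomorphic in the disc by the Fredholm alternative. By the
maximum principle, its norm at the centre would be at most $C$. For $\gamma<1/C$,
this would make $I+K_0$ invertible at the centre.
\end{proof}

\paragraph{An unstable cell}
We start from Rayleigh's triangular jet, see \cite{DR}.

\begin{lemma}\label{Le:Cell}
There exist an even function $W\in C^\infty(\R;[0,1])$ supported in $[-2,2]$, a point
$c_*\in\mathbb C$, and constants $0<r<\frac12\Im c_*$, $\eta\in(0,1)$ and $C>0$ with
the following property. For all $\alpha\in[1,1+\eta]$ and $\sigma\in(0,\eta]$, the
operator $\OS_W$ on $L^2(\R)$ has an eigenvalue $c_0$ with $|c_0-c_*|\leq r/2$, and
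\begin{equation}\label{Eq:CellRes}
\|(\OS_W-c)^{-1}\|\leq C\qquad\text{for all }c\in\Gamma:=\{|c-c_*|=r\}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the inviscid problem.} For a real $W\in H^1(\R)$ and $\Im c>0$, define
on $H^1(\R)$
$$K_W(c)\psi:=(1-\partial_z^2)^{-1}\Big(W''\frac{\psi}{W-c}\Big).$$
Since $H^1(\R)$ is an algebra, multiplication is continuous from $H^{-1}\times H^1$
to $H^{-1}$. Thus $K_W(c)$ is holomorphic in $c$, and depends continuously in norm on
$W\in H^1$, locally uniformly in $c$. It is compact when $W\in C_c^\infty$.

Take $W_0(z):=(1-|z|)_+$. Then $W_0''=\delta_{-1}-2\delta_0+\delta_1$, and $K_{W_0}$
has finite rank. The function
$$\psi=e^{-|z|}-\frac q2\left(e^{-|z-1|}+e^{-|z+1|}\right)$$
belongs to the kernel of $I+K_{W_0}(c)$ provided that $\psi(0)=1-c$ and
$\psi(1)=-cq$. These two conditions amount to $q=ec$ and
$$2c^2-(1+e^{-2})c+2e^{-2}=0 .$$
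As $1+e^{-2}<4/e$, this equation has a root with positive imaginary part. Moreover
$K_{W_0}(c)\to0$ as $c\to i\infty$. By the analytic Fredholm theorem, the points where
$I+K_{W_0}$ is not invertible are isolated.

Lemma \ref{Le:Hurwitz} now shows that, if $W$ is a sufficiently fine even
mollification of $W_0$, then $I+K_W(c_*)$ has a non-trivial kernel for some $c_*$
with $\Im c_*>0$. We fix this $W$. If $\psi\neq0$ is in that kernel, then
$(1-\partial_z^2)\psi\in L^2$ is in the kernel of $I+K^0(c_*)$, where
$$K^0(c):=(W-c)^{-1}W''(1-\partial_z^2)^{-1}\quad\text{on }L^2(\R).$$
This family is compact and holomorphic, and tends to $0$ as $c\to i\infty$. We can
therefore choose $r<\frac12\Im c_*$ such that $I+K^0(c)$ is invertible for
$0<|c-c_*|\leq r$.

\emph{Step 2: adding viscosity.} With $U=W$ in the definition of $T$, we have
$$\OS_W-c=T(I+K(c)),\qquad K(c):=T^{-1}W''D^{-1}.$$
For $g\in H^2$,
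$$T^{-1}g-\frac g{W-c}=i\sigma\,T^{-1}D\Big(\frac g{W-c}\Big).$$
We apply this to $g=W''D^{-1}\omega$ and use \eqref{Eq:T}. For $\alpha\in[1,2]$ and
$|c-c_*|\leq r$, we obtain
$$\|K(c)-K^0(c)\|\leq C(\sigma+\alpha-1).$$
If $\eta$ is small, Lemma \ref{Le:Hurwitz} on the disc of radius $r$ gives
\eqref{Eq:CellRes}. The same lemma on the disc of radius $r/2$ gives $c_0$.
\end{proof}

From now on $W$, $c_*$, $r$, $\Gamma$ and $\eta$ are fixed.

\paragraph{A row of cells in a strong background}
The next lemma is the core of the proof. It assumes no bound on the size of the
background $U_0$, nor on the number of cells.

\begin{lemma}\label{Le:Row}
There exist $L\geq4$ and $\delta\in(0,1)$ with the following property. On a circle
$\mathbb S$ of any length, let $J_m=(z_m-L,z_m+L)$, $1\leq m\leq M$, be pairwise
disjoint arcs. Let
$$U=U_0+U_1,\qquad U_1=\sum_{m=1}^MW(\cdot-z_m),$$
where the real function $U_0\in C^2(\mathbb S)$ vanishes on every $J_m$ and satisfies
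\begin{equation}\label{Eq:Slow}
|U_0'|+|U_0''|\leq\delta\,(1+|U_0|)\quad\text{on }\mathbb S .
\end{equation}
Then, for all $\alpha\in[1,1+\eta]$ and $\sigma\in(0,\eta]$, the operator $\OS_U$ has
at least $M$ eigenvalues inside $\Gamma$, counted with algebraic multiplicity.
\end{lemma}

\begin{proof}
The constants $C$ below do not depend on $\mathbb S$, $M$, $U_0$, $L$, $\delta$,
$\alpha$ or $\sigma$. We first study
$$\OS^\flat:=U+U_1''D^{-1}-i\sigma D=\OS_U-U_0''D^{-1}.$$
For $|c-c_*|\leq r$, the operator
$$Q_c:=(\OS^\flat-c)D=(U-c)D+U_1''-i\sigma D^2$$
is a differential operator. On $J_m$ it coincides, after translation, with
$(\OS_W-c)D$.

Fix $\chi\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$, and set
$\chi_m:=\chi((\cdot-z_m)/L)$. As $L\geq4$, we have $\chi_m=1$ on the support of
$W(\cdot-z_m)$. Every term of the commutator $[Q_c,\chi_m]$ contains a derivative of
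$\chi_m$, and $|U|\leq1$ on $J_m$. Hence
\begin{equation}\label{Eq:Comm}
\|[Q_c,\chi_m]\psi\|\leq\frac CL\left(\|\psi\|_{H^2(J_m)}
+\sigma\|\psi'''\|_{L^2(J_m)}\right).
\end{equation}
By Fourier analysis, on $\mathbb S$ or on $\R$, the function $\psi=D^{-1}\omega$
satisfies
\begin{equation}\label{Eq:Ell}
\|\psi\|\leq\|\omega\|,\qquad
\|\psi\|_{H^2}+\sigma\|\psi'''\|\leq C\left(\|\omega\|+\sigma\|\omega'\|\right).
\end{equation}

\emph{Step 1: a resolvent bound for $\OS^\flat$.} Let $c\in\Gamma$ and
$\omega\in H^2(\mathbb S)$. Set
$$\psi:=D^{-1}\omega,\qquad g:=(\OS^\flat-c)\omega=Q_c\psi,\qquad
X:=\|\omega\|+\sigma\|\omega'\| .$$
Since $T\omega=g-U_1''\psi$, the bounds \eqref{Eq:T} give
\begin{equation}\label{Eq:X}
X\leq C\left(\|g\|+\|U_1''\psi\|\right).
\end{equation}
We view $\chi_m\psi$ as a function on $\R$ and apply \eqref{Eq:CellRes} to
$D(\chi_m\psi)$. This yields
$$\|\chi_m\psi\|\leq\|D(\chi_m\psi)\|\leq C\|Q_c(\chi_m\psi)\|
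\leq C\|g\|_{L^2(J_m)}+C\|[Q_c,\chi_m]\psi\| .$$
We square and sum over $m$. As the arcs are disjoint, \eqref{Eq:Comm} and
\eqref{Eq:Ell} imply
$$\|U_1''\psi\|\leq C\Big(\sum_m\|\chi_m\psi\|^2\Big)^{1/2}\leq C\|g\|+\frac CLX .$$
For $L$ large, \eqref{Eq:X} then gives $X\leq C\|g\|$. Since $\OS^\flat$ has compact
resolvent, it follows that $\Gamma$ lies in its resolvent set and that
\begin{equation}\label{Eq:Flat}
\|(\OS^\flat-c)^{-1}\|\leq C\qquad\text{for all }c\in\Gamma .
\end{equation}

\emph{Step 2: counting the eigenvalues of $\OS^\flat$.} Let $\varphi\in H^2(\R)$ be
an eigenfunction of $\OS_W$ for the eigenvalue $c_0$, with $\|\varphi\|=1$, and let
$\Psi:=D^{-1}\varphi$. We have $(W-c_0-i\sigma D)\varphi=-W''\Psi$. By \eqref{Eq:T}
and \eqref{Eq:Ell},
$$1\leq C\|\Psi\|_{L^2(-2,2)},\qquad\|\Psi\|_{H^2}+\sigma\|\Psi'''\|\leq C .$$
For $\zeta\in\mathbb C^M$, define on $\mathbb S$
$$u_\zeta:=D\Big(\sum_m\zeta_m\chi_m\Psi(\cdot-z_m)\Big).$$
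The terms have disjoint supports, so $|\zeta|\leq C\|u_\zeta\|$. Moreover
$Q_{c_0}\Psi(\cdot-z_m)=0$ on $J_m$. By \eqref{Eq:Comm},
$$\|(\OS^\flat-c_0)u_\zeta\|\leq\frac CL|\zeta|\leq\frac CL\|u_\zeta\| .$$
Let $\Pi:=\frac1{2\pi i}\oint_\Gamma(c-\OS^\flat)^{-1}dc$ be the spectral projection
associated with the interior of $\Gamma$. Then
$$\Pi u_\zeta-u_\zeta=\frac1{2\pi i}\oint_\Gamma
(c-\OS^\flat)^{-1}(\OS^\flat-c_0)u_\zeta\,\frac{dc}{c-c_0}.$$
On $\Gamma$ we have $|c-c_0|\geq r/2$, so \eqref{Eq:Flat} gives
$\|\Pi u_\zeta-u_\zeta\|\leq CL^{-1}\|u_\zeta\|$. We now fix $L$ so large that
Step 1 applies and $CL^{-1}<1$. Then $\Pi$ is injective on the $M$-dimensional space
of the $u_\zeta$, and its rank is at least $M$.

\emph{Step 3: restoring the background.} Let $c\in\Gamma$ and
$u\in H^2(\mathbb S)$. As $U_0U_1=0$, an integration by parts gives
$$\Re\langle Tu,U_0u\rangle=\|U_0u\|^2-(\Re c)\int U_0|u|^2
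+\sigma\Im\int U_0'\,u'\,\overline u .$$
Using \eqref{Eq:Slow} with $\delta\leq1$, and then \eqref{Eq:T}, we find
\begin{align*}
\|U_0u\|^2&\leq\left(\|Tu\|+|c|\,\|u\|\right)\|U_0u\|
+\sigma\|u'\|\left(\|u\|+\|U_0u\|\right)\\
&\leq C\|Tu\|\,\|U_0u\|+C\|Tu\|^2 .
\end{align*}
Thus $\|U_0u\|\leq C\|Tu\|$. A second use of \eqref{Eq:Slow} gives
$\|U_0''T^{-1}\|\leq C\delta$. The adjoint of $T$ is its complex conjugate and $U_0''$
is real, so we also have $\|T^{-1}U_0''\|\leq C\delta$. From \eqref{Eq:Flat} and the
identity
$$(\OS^\flat-c)^{-1}=\left(I-(\OS^\flat-c)^{-1}U_1''D^{-1}\right)T^{-1},$$
we deduce that
$$\|(\OS^\flat-c)^{-1}U_0''D^{-1}\|\leq C\delta .$$
We fix $\delta$ so that the right-hand side is less than $1$. Then
$\OS^\flat+tU_0''D^{-1}-c$ is invertible for all $t\in[0,1]$ and $c\in\Gamma$. The
corresponding spectral projections are norm-continuous in $t$, so they all have the
same rank. At $t=1$ this proves the lemma.
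\end{proof}

\paragraph{Putting all the scales in one profile}
Let $\e\in(0,1]$, and let $(b_k)_{k\geq1}$ be a sequence such that
\begin{equation}\label{Eq:bk}
0<b_k\leq1,\qquad b_k\to0,\qquad\log(1/b_k)=O(k^2).
\end{equation}
Constants may now depend on $\e$ and on this sequence, but not on $k$.

We first build the staircase. Set
$$y_k:=k^{-\e},\quad w_k:=\tfrac12(y_k-y_{k+1}),\quad
v_k:=e^{-\sqrt k},\quad d_k:=v_k-v_{k+1}.$$
Then $w_k$ is comparable to $k^{-1-\e}$, and $2^kd_k\to\infty$. We split
$[y_{k+1},y_k]$ into a ramp and a plateau,
$$R_k:=[y_{k+1},y_{k+1}+w_k],\qquad P_k:=[y_{k+1}+w_k,y_k].$$
For $0<t<1$, let $S(t):=e^{-1/t}/(e^{-1/t}+e^{-1/(1-t)})$, so that $1-S(t)=S(1-t)$.
We define $V_0(0):=0$ and
$$V_0(y):=\begin{cases}
v_{k+1}+d_kS\big((y-y_{k+1})/w_k\big)&\text{in the interior of }R_k,\\
v_k&\text{on }P_k,\\
v_1&\text{on }[1,\pi].
\end{cases}$$
We extend $V_0$ by even reflection and $2\pi$-periodicity. On $[y_{k+1},y_k]$, the
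$j$-th derivative of $V_0$ is $O(k^{2j}e^{-\sqrt k})$. Hence $V_0$ is smooth,
including at $y=0$.

We then fill the plateaus with jets. With $L$ given by Lemma \ref{Le:Row}, set
$$N_k:=2^k,\quad a_k:=4^{-k}b_k,\quad M_k:=\Big\lfloor\frac{w_kN_k}{2L}\Big\rfloor,
\quad y_{k,m}:=y_{k+1}+w_k+\frac{(2m-1)L}{N_k}.$$
For $1\leq m\leq M_k$, the open intervals of radius $L/N_k$ centred at the $y_{k,m}$
are disjoint and contained in $P_k$. For $|y|\leq\pi$, we finally define
\begin{equation}\label{Eq:V}
V_k(y):=a_k\sum_{m=1}^{M_k}W\big(N_k(|y|-y_{k,m})\big),\qquad
V:=V_0+\sum_{k\geq1}V_k .
\end{equation}

\begin{lemma}\label{Le:Profile}
The profile $V$ belongs to $C^2(\R/2\pi\Z)$. It belongs to $C^{s+2}$ for every integer
$s\geq0$ such that $2^{sk}b_k\to0$. Moreover, there exist $\kappa>0$ and $k_0$ such
that the force \eqref{Eq:Force} satisfies, with $\nu_k$ as in \eqref{Eq:nuk},
\begin{equation}\label{Eq:Count}
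\forall k\geq k_0,\quad\forall\,0<\nu\leq\nu_k,\qquad
\dim_H\A(f,\nu)\geq\kappa\,\frac{4^k}{k^{1+\e}} .
\end{equation}
\end{lemma}

\begin{proof}
The functions $V_k$, $k\geq1$, have disjoint supports, and
$\|V_k\|_{C^{s+2}}\leq C_s2^{sk}b_k$. This proves the regularity statements.

Fix a large $k$ and set $Z:=V-V_k-v_k$. We claim that
\begin{equation}\label{Eq:Z}
|Z'|+|Z''|\leq\delta N_k\,(a_k+|Z|).
\end{equation}
By symmetry, it is enough to check this on $[0,\pi]$. We distinguish three regions.
\begin{itemize}
\item On $P_k$ we have $Z=0$, and there is nothing to prove.

\item On the two ramps $R_k$ and $R_{k-1}$ adjacent to $P_k$, we have respectively
$Z=-d_kS(t)$ and $Z=d_{k-1}S(t)$. Here $t\in(0,1)$ is the distance to $P_k$ divided
by the length of the ramp. The explicit formula for $S$ gives
$$S(t)\geq e^{-1/t},\qquad|S'(t)|+|S''(t)|\leq Ct^{-4}e^{-1/t}.$$
If $1/t\leq2\log(1/a_k)$, the last quantity is at most $C\log^4(1/a_k)S(t)$.
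Otherwise it is at most $Ce^{-1/(2t)}\leq Ca_k$. Both ramps have length at least
$C^{-1}k^{-2}$, so \eqref{Eq:bk} yields
$$|Z'|+|Z''|\leq Ck^4\log^4(1/a_k)\,(a_k+|Z|)\leq Ck^{12}(a_k+|Z|).$$
As $k^{12}=o(N_k)$, this gives \eqref{Eq:Z} for large $k$.

\item Everywhere else, $Z=V-v_k$, so that $|Z'|+|Z''|\leq C$. To the right of
$R_{k-1}$ we have $V\geq v_{k-1}$, because $W\geq0$, and so $Z\geq d_{k-1}$. To the
left of $R_k$ we have $V\leq v_{k+1}+4^{-k}$, and so $Z\leq-d_k/2$ for large $k$.
Since $2^kd_k\to\infty$, we again obtain \eqref{Eq:Z}.
\end{itemize}

On the circle of length $2\pi N_k$, set
$$U_0(z):=\frac{Z(z/N_k)}{a_k},\qquad U_1(z):=\frac{V_k(z/N_k)}{a_k},\qquad
U:=U_0+U_1 .$$
Then $V(y)=v_k+a_kU(N_ky)$. As $W$ is even, $U_1$ is a sum of $2M_k$ translates of
$W$, centred at the points $\pm N_ky_{k,m}$. The arcs of radius $L$ around these
points are disjoint, and $U_0$ vanishes on them. Finally, \eqref{Eq:Z} implies
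\eqref{Eq:Slow}. Thus $U$ satisfies the assumptions of Lemma \ref{Le:Row}.

Let $\nu\leq\nu_k$, and let $p$ be an integer in $[N_k,(1+\eta)N_k]$. The parameters
in \eqref{Eq:Scaling} satisfy
$$\alpha\in[1,1+\eta],\qquad\sigma=\frac{\nu^28^k}{\alpha b_k}\leq\eta .$$
By Lemma \ref{Le:Row}, the restriction of $\mathcal L$ to the $p$-th mode has at least
$2M_k$ eigenvalues with positive real part. There are at least $\eta N_k$ such
integers $p$, and different modes are linearly independent. By (F1),
$$\dim_H\A(f,\nu)\geq2\eta N_kM_k .$$
For large $k$ we have $M_k\geq w_kN_k/(4L)$, and \eqref{Eq:Count} follows.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{Th:Lower}]
We apply Lemma \ref{Le:Profile} with two choices of $(b_k)$. In both cases $V$ is not
constant, so $f\neq0$ and $G$ is a fixed multiple of $\nu^{-2}$. In both cases $\nu_k$
decreases to $0$, so that
$$\bigcup_{k\geq k_1}I_k=(0,\nu_{k_1}]\quad\text{for every }k_1 .$$
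It is therefore enough to prove the bounds for $\nu\in I_k$, with $k$ large.

\emph{Finite regularity.} We may assume $\e\leq1$. Take $b_k:=k^{-\e}2^{-sk}$. Then
\eqref{Eq:bk} holds and $f\in C^s$. For $\nu\in I_k$, the Grashof number is comparable
to $k^\e2^{(3+s)k}$, and $k$ is comparable to $\log G$. By \eqref{Eq:Count},
$$\dim_H\A(f,\nu)\geq\kappa'\,\frac{(Gk^{-\e})^{2/(3+s)}}{k^{1+\e}}
\geq\kappa''\,\frac{G^{2/(3+s)}}{(\log G)^{1+2\e}} .$$
As $\e$ is arbitrary, this proves \eqref{Eq:Main}.

\emph{Smooth forces.} Take $\e=1$ and set
$$q_k:=\sup_{G\geq2^k}\frac{\log h(G)}{\log G}.$$
This sequence is finite for large $k$ and decreases to $0$. Choose a non-decreasing
sequence $s_k\to\infty$ with $1\leq s_k\leq k$ and $q_ks_{k+1}\to0$, and take
$b_k:=2^{-ks_k}$. Then \eqref{Eq:bk} holds and $f\in C^\infty$. For $\nu\in I_k$ with
$k$ large,
$$2^k\leq G\leq C\,2^{(k+1)(3+s_{k+1})}.$$
Hence $\log h(G)\leq q_k\log G=o(k)$, uniformly for $\nu\in I_k$. For large $k$, this
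gives $h(G)\leq\kappa4^kk^{-2}$, and \eqref{Eq:Count} concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{Th:Upper}}\label{Se:Upper}

Periodisation also suggests the correct upper bound. Replacing $f$ by $N^3f(N\,\cdot)$
tiles the torus with $N^2$ copies of the same flow and multiplies $G$ by $N^3$. The
quantity $G^{2/3}$ is proportional to the number of tiles, whereas the right-hand side
of \eqref{Eq:CFT} is not. This points to the scales larger than one tile as the
origin of the logarithm, and we estimate those scales separately.

Let $e_\xi$, $\xi\in\Z^2$, be the $L^2$-normalised Fourier basis. The Biot--Savart
operator is given by $Be_\xi=\beta(\xi)e_\xi$ for $\xi\neq0$, with
$|\beta(\xi)|=|\xi|^{-1}$. All constants in this section are absolute.

\begin{lemma}\label{Le:Trace}
Let $\varphi_1,\dots,\varphi_n\in H^2(\T^2)$ be real, of mean zero and orthonormal in
$L^2$. Set $E:=\sum_j\|\nabla\varphi_j\|^2$. Then $n^2\leq CE$ and, for every
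$\omega\in H^1(\T^2)$,
$$\Big|\sum_{j=1}^n\int_{\T^2}(B\varphi_j\cdot\nabla\omega)\,\varphi_j\Big|
\leq CE^{1/4}\|\nabla\omega\| .$$
\end{lemma}

\begin{proof}
Let $\rho:=\sum_j\varphi_j^2$. By (F3), $\|\rho\|^2\leq CE$. As $\int\rho=n$, we get
$n^2\leq CE$. We split $B=B_1+B_2$, where $B_1$ keeps the frequencies
$0<|\xi|\leq\sqrt n$ and $B_2$ keeps the others.

\emph{Low frequencies.} We expand $B_1\varphi_j$ and sum over $j$ first. By the
Cauchy--Schwarz inequality and two applications of Bessel's inequality,
\begin{align*}
\Big|\sum_j\int(B_1\varphi_j\cdot\nabla\omega)\varphi_j\Big|
&\leq\sum_{0<|\xi|\leq\sqrt n}\Big|\sum_j\langle\varphi_j,e_\xi\rangle
\int(\beta(\xi)\cdot\nabla\omega)\,e_\xi\,\varphi_j\Big|\\
&\leq\sum_{0<|\xi|\leq\sqrt n}\|(\beta(\xi)\cdot\nabla\omega)\,e_\xi\|
\leq C\sqrt n\,\|\nabla\omega\| .
\end{align*}

\emph{High frequencies.} Let $\tau:=\sum_j|B_2\varphi_j|^2$. We bound $\tau$ in $L^2$
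by duality, as in \cite{Lieb}. For a real $g\in L^2$, with Fourier coefficients
$\widehat g$,
$$\Big|\int g\tau\Big|=\Big|\sum_j\langle B_2^*gB_2\varphi_j,\varphi_j\rangle\Big|
\leq\sqrt n\,\|B_2^*gB_2\|_{\mathrm{HS}},$$
where $\mathrm{HS}$ denotes the Hilbert--Schmidt norm. Using
$2|\xi|^{-2}|\xi'|^{-2}\leq|\xi|^{-4}+|\xi'|^{-4}$, we have
$$\|B_2^*gB_2\|_{\mathrm{HS}}^2
\leq C\sum_{|\xi|,|\xi'|>\sqrt n}\frac{|\widehat g(\xi'-\xi)|^2}{|\xi|^2|\xi'|^2}
\leq C\|g\|^2\sum_{|\xi|>\sqrt n}\frac1{|\xi|^4}\leq\frac Cn\|g\|^2 .$$
Thus $\|\tau\|\leq C$. By H\"older's inequality,
$$\Big|\sum_j\int(B_2\varphi_j\cdot\nabla\omega)\varphi_j\Big|
\leq\int|\nabla\omega|\,\tau^{1/2}\rho^{1/2}
\leq\|\nabla\omega\|\,\|\tau\|^{1/2}\|\rho\|^{1/2}\leq CE^{1/4}\|\nabla\omega\| .$$
Since $\sqrt n\leq CE^{1/4}$, the two estimates prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Upper}]
We may assume $f\neq0$, as the attractor is $\{0\}$ otherwise. Let $u$ be a trajectory
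in $\A(f,\nu)$, with vorticity $\omega$. The linearised vorticity operator is
$$\mathcal L(t)\varphi=\nu\Delta\varphi-u\cdot\nabla\varphi-B\varphi\cdot\nabla\omega .$$
The transport term is skew-symmetric. Lemma \ref{Le:Trace} and Young's inequality give
$$\sum_j\langle\mathcal L(t)\varphi_j,\varphi_j\rangle
\leq-\nu E+CE^{1/4}\|\nabla\omega\|
\leq-\frac\nu2E+C\nu^{-1/3}\|\nabla\omega\|^{4/3}.$$
On the other hand, the enstrophy balance yields
$$\frac d{dt}\|\omega\|^2+\nu\|\nabla\omega\|^2\leq\frac{\|f\|^2}\nu .$$
Hence $\frac1t\int_0^t\|\nabla\omega\|^2\leq\nu^2G^2+o(1)$ as $t\to\infty$, uniformly
on the attractor. By Jensen's inequality and the bound $n^2\leq CE$,
$$\limsup_{t\to\infty}\ \sup_{u(0)\in\A(f,\nu)}\ \frac1t\int_0^t\mathrm{Tr}_n
\leq-\frac\nu Cn^2+C\nu G^{4/3}.$$
The theorem follows from (F2).
\end{proof}

\section{Conclusion and open questions}\label{Se:Ccl}

On a fixed torus, a fixed force can make the dimension of the global attractor tend to
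infinity, and $2/3$ is the largest possible exponent. Our method does not answer the
following questions.
\begin{itemize}
\item \underline{More regular forces:} is there a smooth force with polynomial growth
of the dimension, or an analytic force with unbounded dimension? Our construction
needs infinitely many flat plateaus, so it does not apply to analytic forces. In
particular it says nothing about a fixed Kolmogorov force $(\sin Ny,0)$ with $N\geq2$.
We do not know whether the exponent $2/(3+s)$ is optimal for $s\geq1$.

\item \underline{The remaining logarithm:} can a single force satisfy
$\dim_H\A(f,\nu)\geq\kappa G^{2/3}$ for all large $G$? In our construction the scales
share the available area, so the widths $w_k$ must be summable. This is the source of
the loss in \eqref{Eq:Main}.

\item \underline{Minimal attractors:} Kolmogorov's original conjecture remains out of
reach of this approach. A large unstable manifold gives a large global attractor, but
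it does not determine where typical trajectories settle.
\end{itemize}

\end{document}
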